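\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\S{\Sigma}
\def\p{\partial}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\m{\mathfrak{m}}
\def\veps{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Existence of Bartnik mass minimisers]{Existence of Bartnik mass minimisers, compactness at the boundary, and strict monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartnik conjectured that his quasi-local mass is attained by a static vacuum extension. We reduce this to a problem at the boundary, with no smallness, symmetry or convexity assumption beyond positive mean curvature. If a minimising sequence converges smoothly on a mean convex, outer-minimising collar of the boundary, however thin, then the Bartnik mass is attained by a smooth, asymptotically flat, static vacuum extension. No curvature, volume or uniform decay bound is assumed outside the collar.

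It follows that the Bartnik mass strictly increases when a region is enlarged, unless the added part is a piece of a static vacuum minimiser. The proof uses Ricci flow with surgery to produce competitors for the Bartnik mass.
\end{abstract}

\maketitle

\section{Introduction}

Bartnik's quasi-local mass \cite{B89} measures a compact region by the infimum of the ADM masses of its asymptotically flat extensions. Along with the definition, Bartnik conjectured that the infimum is attained by a static vacuum metric \cite{B89,B02}. This would turn an infimum over a space of manifolds into a boundary value problem, and it is the central question about the Bartnik mass.

Throughout, $\Omega$ is a compact, connected, orientable Riemannian $3$-manifold with scalar curvature $R\geq0$. Its boundary $\S$ is a sphere, with induced metric $g$ and mean curvature $H>0$.

\begin{definition}
An \emph{admissible extension} of $\Omega$ is a smooth asymptotically flat manifold $(M,\gamma)$ with $R\geq0$, diffeomorphic to $\R^3$ minus an open ball, whose boundary is $(\S,g)$, has mean curvature $H_+\leq H$, and is outer-minimising. The \emph{Bartnik mass} $\m_B=\m_B(\Omega)$ is the infimum of the ADM masses of admissible extensions. An extension attaining it is a \emph{minimiser}.
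\end{definition}

This is the mass $\m_3$ of McCormick \cite{Mc}, with the customary restriction on the topology of $M$. Its relation to other versions of the definition is studied in \cite{J,Mc}.

An extension is \emph{static vacuum} if it carries a function $V>0$ with $\nabla^2V=V\Ric$ and $\Delta V=0$. By work of Corvino \cite{Co} and of Anderson and Jauregui \cite{AJ}, a minimiser is static vacuum, provided the non-degeneracy condition is stable under perturbation. Much less is known about existence. Static extensions have been constructed perturbatively, beginning with Miao \cite{Mi03}, and An and Huang \cite{AH} have recently shown that those near Euclidean space are local minimisers. On the other hand, the infimum is not attained for non-round horizons \cite{MS}, nor, under a no-horizon condition, for certain flat balls whose boundary touches itself in $\R^3$ \cite{AJ}. See \cite{A19} for a survey.

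The obstacle to the direct method is that $R\geq0$ and a mass bound give very little compactness. A minimising sequence may develop thin wells and necks, collapse, or lose mass at infinity. Even when the mass tends to zero, the convergence obtained by Dong and Song \cite{DS} holds only after excision, and in a weak topology. We show that all such degenerations can be removed once the sequence is under control at the boundary, in the following sense.

\begin{definition}
A \emph{collar} is a metric $\gamma_C$ with $R\geq0$ on $\S\times[0,1]$ such that every leaf $\S_z=\S\times\{z\}$ has positive mean curvature, and $\S_0$ has metric $g$ and mean curvature at most $H$. A minimising sequence $(M_i,\gamma_i)$ is \emph{compact at the boundary} if neighbourhoods of $\p M_i$ can be identified with $\S\times[0,1]$ so that $\gamma_i$ converges smoothly there to a collar, and $\S_1$ is outer-minimising in each $M_i$.
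\end{definition}

\begin{definition}
An \emph{enlargement} of $\Omega$ is a union $\Omega\cup W$, where $W\cong\S\times[0,1]$ has $R\geq0$, its outer boundary has positive mean curvature, and its inner boundary is $(\S,g)$, has mean curvature in $(0,H]$, and is strictly outer-minimising in $W$. The mass $\m_B(\Omega\cup W)$ is defined using the outer boundary.
\end{definition}

The idea of the proof is to run Ricci flow with surgery on an almost minimising extension for a time $t$. Gluing the result back onto the collar costs only $O(t)$ in mass. The flow creates scalar curvature, which can be traded for mass by a conformal change, and a region that is not nearly flat at scale $\sqrt t$ would yield a gain of order $\sqrt t$. Such regions are therefore absent.

Combining Ricci flow with conformal changes to lower the mass is an idea of Haslhofer \cite{Has}. We also draw on Hamilton's estimate for minimal surfaces under the flow \cite{Ham}, and on Anderson's convergence theory for metrics with curvature in $L^2$ \cite{A97}.

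Sections \ref{S-glue} and \ref{S-flow} contain the gluing and the Ricci flow estimates. In Section \ref{S-limit} we extract a static limit. We show in Section \ref{S-complete} that it is complete, and in Section \ref{S-ends} that it is a minimiser. The main theorems are deduced in Section \ref{S-main}.

We fix some conventions. Asymptotic flatness and the ADM mass $\m_{ADM}$ are as in \cite{Mc}, and $\nu$ points towards infinity. The metric $u^4\gamma$ has scalar curvature $u^{-5}(-8\Delta u+Ru)$, and boundary mean curvature $H_++4\p_\nu u$ if $u=1$ on $\S$. If $u$ is harmonic near infinity and $u=u_\infty+B/|x|+o(1/|x|)$, then
\begin{equation}\label{eq-mass}
\m_{ADM}(u^4\gamma)=u_\infty^2\,\m_{ADM}(\gamma)+2u_\infty B.
\end{equation}

We write $\A(S)$ for the least area of a surface enclosing a connected surface $S$. A surface realising it is $C^{1,1}$ and is minimal away from $S$ \cite{HI}. It is connected, because closed surfaces in $\R^3$ separate. We often use the \emph{density estimate}: if the boundary of a region minimises area in a ball $B$ of radius $r$ centred on that boundary, then the region fills a definite fraction of $B$, and its boundary has area at least $c\Vol(B)/r$ in $B$. The constants depend only on the doubling and Poincar\'e constants.

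\subsection*{Summary of main results}

Suppose that $\m_B(\Omega)$ is finite.

Theorem \ref{thm-exist} shows that three statements are equivalent: $\Omega$ has a minimiser whose boundary is strictly mean convex and strictly outer-minimising; some minimising sequence is compact at the boundary; and some enlargement of $\Omega$ has the same Bartnik mass. The minimiser obtained is smooth and static vacuum, with $H_+=H$.

Theorem \ref{thm-mono} shows that $\m_B(\Omega\cup W)>\m_B(\Omega)$ for every enlargement, unless $W$ is a piece of a static vacuum minimiser. Rigidity of this kind was noted in \cite[\S2]{A19} on the assumption that a minimiser exists. Here existence is part of the conclusion.

We do not prove compactness at the boundary for any new class of data. The results reduce the existence conjecture to that estimate, and do not settle it unconditionally.

\section{Gluing extensions to a collar}\label{S-glue}

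From now on $\m_B<\infty$, and $\mu:=\sqrt{|\S|/16\pi}$. The first lemma is the familiar `bag of gold' construction.

\begin{lemma}\label{lem-mu}
We have $\m_B\leq\mu$.
\end{lemma}

\begin{proof}
On an admissible extension, let $k$ be a positive harmonic function asymptotic to $1/|x|$. Fix $\mu'>\mu$ and, for large $\rho$, put $y=\mu'/2\rho+\rho k$. Let $u$ be a smooth concave function of $y$, equal to $y$ for $y\leq\frac12$ and to $1$ for $y\geq2$. Then $u^4\gamma$ has $R\geq0$ and equals $\gamma$ inside $\{|x|=\rho/4\}$. By \eqref{eq-mass}, its mass tends to $\mu'$ as $\rho\to\infty$.

By radial projection, enclosing surfaces in $\{|x|\geq\sqrt\rho\}$ have area at least $(1-o(1))16\pi\mu'^2>|\S|$. A least-area surface enclosing $\S$ is connected, and by the density estimate it cannot cross $\{\sqrt\rho\leq|x|\leq\rho/4\}$. It therefore lies where the metric is unchanged, so $u^4\gamma$ is admissible.
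\end{proof}

Fix a collar $\gamma_C$, and write $\S_*=\S_{3/4}$. Constants in this section depend only on the collar, and $|\S_*|$ is measured in $\gamma_C$.

\begin{lemma}\label{lem-outer}
There is $\delta_0>0$ with the following property. Let $(M,\gamma)$ be asymptotically flat with boundary $\S_0$. If $\|\gamma-\gamma_C\|_{C^1(\{z\leq3/4\})}\leq\delta_0$ and $\A(\S_*)\geq|\S_*|-\delta_0$, then $\p M$ is strictly outer-minimising.
\end{lemma}

\begin{proof}
Let $E$ be the region between $\p M$ and a least-area enclosing surface $S$. The unit normal field of the leaves has divergence at least $c>0$. Apply the divergence theorem to $E\cap\{z<\frac34\}$, and compare $\A(\S_*)$ with the outer boundary of $E\cup\{z\leq\frac34\}$. Adding the two inequalities gives
\[
|S|\geq|\p M|+c\Vol(E\cap\{z<\tfrac34\})-C\delta_0 .
\]
So this volume is at most $C\delta_0$. For small $\delta_0$, the density estimate shows that $\overline E$ misses $\S_{1/2}$, and by minimality $E\subset\{z<\frac12\}$. The divergence theorem now gives $|S|\geq|\p M|+c\Vol(E)$, so $E$ is empty.
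\end{proof}

Fix $0<\delta\leq\delta_0/4$ with $|\S_*|-\delta>|\S|$.

\begin{definition}
An \emph{$\veps$-competitor} is a smooth, complete, asymptotically flat manifold $(X,\gamma_X)$ without boundary, containing the band $\{\frac1{16}\leq z\leq\frac78\}$, such that:
\begin{enumerate}[(i)]
\item $R\geq0$, and $R$ has compact support;
\item the region outside $\S_{1/16}$ is diffeomorphic to $\R^3$ minus a ball;
\item $\|\gamma_X-\gamma_C\|_{C^4}\leq\veps$ on the band;
\item $\A(\S_*)\geq|\S_*|-\delta$ and $\m_{ADM}(X)\leq\m_B+\veps$.
\end{enumerate}
\end{definition}

To a competitor we associate a manifold $(M,\tilde\gamma)$ with boundary $\S$. The metric is $\gamma_C$ for $z\leq\frac18$, is $\gamma_X$ outside $\S_{1/4}$, and is interpolated by a fixed cut-off in between. Its scalar curvature $\tilde R$ is at least $-C\veps$ on $\{\frac18\leq z\leq\frac14\}$ and is nonnegative elsewhere. Let $\varphi=1-a/|x|+o(1/|x|)$ be the harmonic function on $M$ that vanishes on $\S$.

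\begin{lemma}\label{lem-cap}
For small $\veps$ we have $a\leq C$, $\p_\nu\varphi\geq c$ on $\S$, and $\varphi\geq c$ outside $\S_{1/8}$.
\end{lemma}

\begin{proof}
Fix $p\in\S_{1/2}$, and let $G\sim1/|x|$ be the Green's function of $X$ with pole $p$. We first bound $G_0:=\max_{\S_*}G$. Write $d$ for the distance to $p$. On $D=\{\frac14\leq z\leq\frac34\}$, the Harnack inequality and comparison with the Dirichlet Green's function of the band give $G\geq c(G_0+1/d)$.

Solving a Neumann problem gives a vector field $Y$ on $D$, with $|Y|\leq C/d^2$, which is divergence free except for a source at $p$, is tangent to $\S_{1/4}$, and has $Y\cdot\nu=1$ on $\S_*$. If $E$ is a bounded open set containing $p$, the flux of $Y$ through $\p E\cap D$ is the area of $\S_*\setminus E$.

Let $q>0$, and suppose that $G_0\geq C/q^2$ for a large $C$. Then $(1+qG)^4\geq|Y|$ on $D$. Hence the area of $\p E$ in the metric $(1+qG)^4\gamma_X$ is at least the $\gamma_X$-area of $\S_*\setminus E$ plus that of the part of $\p E$ outside $\S_*$. This sum is at least $\A(\S_*)$. The conformal metric has $R\geq0$ and a second end at $p$, so the Penrose inequality \cite{Br} gives
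\[
\mu+\veps+2q\geq\m_{ADM}(X)+2q\geq\sqrt{(|\S_*|-\delta)/16\pi}.
\]
This is false for small $q$ and $\veps$. Therefore $G_0\leq C$.

Now let $\eta=\max_{\S_*}\varphi$. Outside $\S_*$ we have $1-\varphi\geq(1-\eta)G/G_0$, so $a\geq c(1-\eta)$. Also $4\pi a=\int_\S\p_\nu\varphi\leq C\eta$. Thus $\eta\geq c$, and the Harnack inequality, the Hopf lemma and the maximum principle finish the proof.
\end{proof}

\begin{prop}\label{prop-energy}
Let $X$ be an $\veps$-competitor, with $\veps$ small.
\begin{enumerate}[(a)]
\item There is a function $u$, harmonic outside $\S_{1/2}$ and with $|u-1|\leq C\veps$, such that $(M,u^4\tilde\gamma)$ is admissible and has mass at most $\m_{ADM}(X)+C\veps$.
\item There is a function $v$ on $M$, with $v=1$ on $\S$, such that
\[
\int_M|\nabla v|^2+\int_{M\setminus\{z<1/2\}}\tilde Rv^2\leq C\veps.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $f=\zeta\tilde R$, where $\zeta$ is a fixed cut-off vanishing for $z\leq\frac14$ and equal to $1$ outside $\S_{1/2}$. Solve $-8\Delta v+fv=0$ with $v=1$ on $\S$ and at infinity, so that $0<v\leq1$.

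Let $\zeta_1\geq0$ be a fixed function, supported in $\{0<z<\frac12\}$ and equal to $1$ on $\{\frac18\leq z\leq\frac14\}$. Solve $-8\Delta\psi=\zeta_1$ with $\psi=0$ on $\S$ and at infinity. The Poincar\'e inequality on the collar bounds the energy of $\psi$. Elliptic estimates and the maximum principle then bound $\psi$, $\p_\nu\psi$ and the flux of $\psi$ at infinity. By Lemma \ref{lem-cap}, $\p_\nu\psi\leq\Lambda\p_\nu\varphi$ on $\S$ for a uniform constant $\Lambda$. Put
\[
u=1-\theta(1-v)+C_1\veps(\psi-\Lambda\varphi),\qquad0\leq\theta\leq\theta_0 .
\]
If $C_1$ is large and $\theta_0,\veps$ are small, then
\[
-8\Delta u+\tilde Ru=-\theta fv+C_1\veps\zeta_1+\tilde Ru\geq0,
\]
while $u=1$ and $\p_\nu u\leq0$ on $\S$. Moreover $u-1$ is $O(\theta+\veps)$, both uniformly on $M$ and in $C^1(\{z\leq\frac34\})$. So $u^4\tilde\gamma$ is admissible by Lemma \ref{lem-outer}, with $\theta_0$ independent of $\veps$.

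By Green's formula, the coefficient of $1/|x|$ in $1-v$ is $\frac1{32\pi}\int fv\varphi$. As $0\leq\m_{ADM}(X)\leq C$, equation \eqref{eq-mass} gives
\[
\m_B\leq\m_{ADM}(u^4\tilde\gamma)\leq\m_{ADM}(X)+C\veps-c\,\theta\int fv\varphi .
\]
Taking $\theta=0$ proves (a). Taking $\theta=\theta_0$ and using Lemma \ref{lem-cap} gives $\int fv\leq C\veps$. Finally, multiplying the equation for $v$ by $1-v$ shows that $\int(8|\nabla v|^2+fv^2)=\int fv$.
\end{proof}

\section{Smoothing by Ricci flow}\label{S-flow}

Until the end of Section \ref{S-ends} we make the following assumption.

\begin{enumerate}
\item[(H)] The collar $\gamma_C$ extends to $\S\times[0,2)$. There are $\veps_i$-competitors $X_i$ with $\veps_i\to0$, harmonically flat at infinity and containing $\S\times(0,2)$, whose metrics converge smoothly to $\gamma_C$ on compact subsets of $\S\times(0,2)$. Moreover $\A(\S_z)\to|\S_z|$ for each $z\in(0,1)$.
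\end{enumerate}

We use Perelman's Ricci flow with surgery \cite{P,KL08}, starting from a closed orientable $3$-manifold with $R\geq0$. It preserves $R\geq0$, and Hamilton--Ivey pinching gives $|\Rm|\leq C(R+1/t)$. A region of spacetime is \emph{unscathed} if no surgery affects it.

Given the initial metric and $s>0$, the surgery parameter can be chosen so that the following hold whenever $r,\kappa,L^{-1}\geq s$ and $s\leq t\leq1$. The constants depend neither on $s$ nor on the initial metric.

\begin{enumerate}
\item[(P1)] If $B_0(x,r)$, rescaled to unit size, is sufficiently $C^2$-close to a Euclidean ball, then $B_0(x,cr)\times[0,\min(cr^2,1)]$ is unscathed and $|\Rm|\leq Cr^{-2}$ there.
\item[(P2)] Suppose that $2r^2<t$, that $B_t(x,r)\times[t-r^2,t]$ is unscathed with $|\Rm|\leq r^{-2}/3$, and that $\Vol B_t(x,r)\geq r^3/L$. Then $|\nabla R|\leq CR^{3/2}$ at each point of $B_t(x,Lr)$ where $R\geq K_1(L)r^{-2}$.
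\item[(P3)] Suppose that $r\leq\bar r(\kappa)\sqrt t$, and that $B_t(x,r)$ has sectional curvature at least $-r^{-2}$ and volume at least $\kappa r^3$. Then $B_t(x,r/4)\times[t-\tau(\kappa)r^2,t]$ is unscathed and $R\leq K_2(\kappa)r^{-2}$ there.
\end{enumerate}

Statements (P2) and (P3) are \cite[6.3(b) and 6.8]{P}. Statement (P1) is pseudolocality. It holds for singular Ricci flows by Lai \cite{Lai}, combined with Chen's local curvature estimate \cite{Ch}. It passes to flows with a suitably small surgery parameter, because these converge to a singular flow \cite{KL17}. Under (P1), bounds on derivatives of the initial curvature also persist \cite[Theorem 3.29]{MT}.

\begin{prop}\label{prop-flow}
There are $t_0>0$ and, for large $i$, Ricci flows with surgery $\gamma_i(t)$ satisfying \textup{(P1)--(P3)} with $s=\veps_i^2$, with the following properties.
\begin{enumerate}[(a)]
\item Initially $\gamma_i$ agrees with the metric of $X_i$ on $\S\times(0,2)$. Each compact subset of this region is unscathed for a time independent of $i$, during which $\|\gamma_i(t)-\gamma_i(0)\|_{C^k}\leq C_kt$ on it.
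\item Let $t\in[\veps_i,t_0]$ not be a surgery time. The time-$t$ slice contains a region $Z_{i,t}$, bounded by $\S_{1/16}$ and by a sphere at distance at least $i$ from $\S_*$. For some harmonic $w$ with $|w-1|\leq\veps_i$, the manifold $(Z_{i,t},w^4\gamma_i(t))$ is part of a $Ct$-competitor $X_{i,t}$, in which $\A(\S_*)\geq|\S_*|-\delta/2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Closing up.} Near infinity the metric of $X_i$ is $\omega^4dx^2$ with $\omega$ harmonic, so $y=1/(|x|\omega)$ is harmonic on $X_i$ there. Choose $\lambda$ very large, depending on $i$. Multiply the metric by the fourth power of a concave function of $y$ which equals $1$ for $|x|\leq\lambda$ and is a multiple of $y$ near infinity. The result extends smoothly over the point at infinity, and has $R\geq0$. Let $\gamma_i(t)$ be its flow.

Then (P1) gives (a). It also gives
\begin{equation}\label{eq-far}
|\p^k(\gamma_i(t)-\gamma_i(0))|\leq C_k\lambda^{-2-k}\quad\text{on }\{\lambda/8\leq|x|\leq3\lambda/4\},\quad t\leq1.
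\end{equation}
Let $S_\lambda=\{|x|=\lambda/5\}$. This will be the outer boundary of $Z_{i,t}$.

\emph{Enclosing areas.} Fix $z_0<\frac34$ with $|\S_{z_0}|\geq|\S_*|-\delta/8$. Fix a smooth nonincreasing function $h(z)\geq0$, supported in $\{z<\frac34\}$, which exceeds twice the mean curvature of $\S_{z_0}$ on that leaf. As long as $\S_{z_0}$ and $S_\lambda$ lie in one component of the slice, the region between them is $S^2\times[0,1]$, since it arises from $S^2\times[0,1]$ by surgery on spheres. Let $F(t)$ be the minimum of
\[
|\p E|+\int_{E^c}h
\]
over subsets $E$ of this region that contain $\S_{z_0}$, where $\p E$ is the outer boundary. Then $F(0)\geq|\S_*|-\delta/4$, and $F(t)$ is at most the area of any surface enclosing $\S_*$.

Both $\S_{z_0}$ and $S_\lambda$ are barriers, so for a minimiser $\p E$ is smooth and stable, with mean curvature $h$. By minimality, $E^c$ is connected and each component of $E$ meets the support of $h$. So one component of $\p E$ separates $\S_{z_0}$ from $S_\lambda$, and all the others meet the support of $h$. The latter have area at least $c$, so the number of components is bounded.

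Let $\Pi$ be the second fundamental form of $\p E$ and $K$ its Gauss curvature. Stability gives $\int(\Ric(\nu,\nu)+|\Pi|^2)\leq\int|\nabla h|$. By the Gauss equation, with $E$ held fixed,
\begin{align*}
-\frac{d}{dt}|\p E|&=\int_{\p E}\big(R-\Ric(\nu,\nu)\big)\\
&=\int_{\p E}\big(2K-h^2+|\Pi|^2+\Ric(\nu,\nu)\big)\leq C .
\end{align*}
Using a minimiser at time $t$ as a competitor at slightly earlier times, we see that $F(t)+Ct$ is nondecreasing between surgeries.

At a surgery time, no surgery sphere separates $\S_{z_0}$ from $S_\lambda$, since its area is less than $F$. Nor does the new minimising surface meet a surgery cap. Indeed, near a cap of scale $\sigma$ we have $R\geq c\sigma^{-2}$ out to a distance much larger than $\sigma$. The radius bound for stable minimal surfaces \cite{SY} would confine the component in question to a small $3$-ball, contrary to the description above. So the new minimiser is a competitor just before the surgery, and $F$ does not jump down. Hence $F\geq|\S_*|-\delta/3$ up to a uniform time $t_0$.

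\emph{Reopening.} Interpolate between $\gamma_i(t)$ and the metric of $X_i$ on $\{\lambda/4\leq|x|\leq\lambda/2\}$, and restore the end of $X_i$. By \eqref{eq-far}, $R\geq-C\lambda^{-4}$ on this annulus. Solve $-8\Delta w=2C\lambda^{-4}\zeta_\lambda$ with $w\to1$, where $\zeta_\lambda$ is a cut-off equal to $1$ on the annulus and supported in $\{\lambda/5<|x|<\lambda\}$. The Sobolev inequality on the end and the maximum principle give $0\leq w-1\leq C\lambda^{-2}$.

Multiplying the metric by $w^4$ restores $R\geq0$ and changes the mass by $O(1/\lambda)$. This defines $X_{i,t}$. The coordinate spheres outside $S_\lambda$ are mean convex, so the bound on $F$ gives the bound on $\A(\S_*)$.
\end{proof}

Let $Z_{i,t}'$ be the part of $Z_{i,t}$ outside $\S_{1/2}$. Proposition \ref{prop-energy} and the Poincar\'e inequality on the collar give functions $v_t$, depending also on $i$, such that in the metric $\gamma_i(t)$
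\begin{equation}\label{eq-energy}
\int_{Z_{i,t}'}\big(|\nabla v_t|^2+Rv_t^2\big)+\int_{\{1/2\leq z\leq3/4\}}(1-v_t)^2\leq Ct .
\end{equation}
The next lemma turns smallness of $R$ into control of the full curvature.

\begin{lemma}\label{lem-gap}
Given $\kappa,L,\eta>0$, there is $\beta>0$ such that the following holds for large $i$ and $t\in[\veps_i,t_0]$. Suppose that $B=B_t(x,\sqrt t/2)$ satisfies
\[
|\Rm|\leq1/t\ \text{ on }B,\qquad\Vol B\geq\kappa t^{3/2},\qquad\int_BR\leq\beta\sqrt t .
\]
Then $B_t(x,L\sqrt t)\times[t/8,t]$ is unscathed with $|\Rm|\leq\eta/t$, and
\begin{equation}\label{eq-gap}
|\Rm|^2(x,t')\leq C(\kappa)\,t^{-5/2}\int_BR\qquad\text{for }t'\in[t/4,t/2].
\end{equation}
\end{lemma}

\begin{proof}
For the first claim, take a sequence of counterexamples with $\beta\to0$ and $i\to\infty$, rescaled so that $t=1$. By (P3), the curvature is bounded on a backward parabolic neighbourhood of $x$ of definite size. So (P2) applies, and gives $K_*>R(x)$ such that $|\nabla R|\leq CR^{3/2}$ wherever $R\geq K_*$ in $B_1(x,2L+1)$.

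Let $d$ be the smaller of $2L$ and the distance from $x$ to $\{R\geq K_*\}$. The curvature is uniformly bounded on $B_1(x,d+c)$. By volume comparison, (P3) applies with uniform constants at every point of $\overline{B_1(x,d)}$. The flows therefore subconverge on a connected backward neighbourhood of this ball.

In the limit, $R\geq0$ vanishes at $(x,1)$ and $(\p_t-\Delta)R=2|\Ric|^2$. By the strong maximum principle the limit is flat. Hence $d=2L$, and $|\Rm|\to0$ on $B_1(x,2L)\times[1-\tau,1]$ for some $\tau=\tau(\kappa,L)$.

Applying this with $L=1$ shows that the hypotheses at $x$ persist backwards for a definite time, with no loss of volume in the limit. After finitely many steps they hold at all times in $[\frac18,1]$. Applying the previous argument at each such time proves the first claim.

For \eqref{eq-gap}, we may assume that $L\geq2$ and that $\eta$ is small, so the rescaled flow has bounded geometry near $x$. Let $P=B_1(x,\frac14)\times[\frac18,\frac12]$. Since $(\p_t-\Delta)|\Rm|^2\leq C|\Rm|^2$, the mean value inequality gives $|\Rm|^2(x,t')\leq C\int_P|\Ric|^2$. Since $R\geq0$, Duhamel's formula and the lower bound for the Dirichlet heat kernel give $R(\cdot,1)\geq c\int_P|\Ric|^2$ on $B_1(x,\frac14)$.
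\end{proof}

\section{Construction of a static limit}\label{S-limit}

Decrease $t_0$ so that none of the \emph{dyadic times} $2^{-j}t_0$ is a surgery time for any $i$. Let $t_i$ be the least dyadic time with $t_i\geq\veps_i$. Let $(M_i,\hat\gamma_i)$ be the admissible extension obtained from $X_{i,t_i}$ by Proposition \ref{prop-energy}(a). Its mass $m_i$ is at most $\m_B+Ct_i$, and $\hat\gamma_i\to\gamma_C$ smoothly on compact subsets of $\S\times[0,2)$. On $Z'_{i,t_i}$ it differs from $\gamma_i(t_i)$ by a harmonic conformal factor tending uniformly to $1$.

Let $r_i$ be the $W^{2,2}$ harmonic radius of $\gamma_i(t_i)$. We recall that it is bounded below in the interior of any region on which $\int|\Rm|^2$ is bounded and all small balls satisfy $\Vol B(x,r)\geq cr^3$ \cite{A97,Pe}.

For each $k$, consider $\{z\leq\frac34\}$ together with the points that can be reached from $\S_*$ by a path outside $\S_*$, of length at most $k$, along which $r_i\geq1/k$. We apply the convergence theorem of \cite{A97,Pe} to these sets and pass to a diagonal subsequence. This gives a connected, possibly incomplete manifold $(N,\gamma)$ with boundary $\S$, containing $(\S\times[0,2),\gamma_C)$.

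Compact subsets of $N$ embed in $M_i$ for large $i$, and we suppress these embeddings from the notation. On such subsets, $\hat\gamma_i\to\gamma$ uniformly and weakly in $W^{2,2}$, as does $\gamma_i(t_i)$ outside $\S_{1/2}$. By construction:
\begin{equation}\label{eq-max}
\begin{gathered}
\text{if $x\in N$ and $r_i$ is uniformly bounded below on $B_{t_i}(x,2r)$,}\\
\text{then $B(x,r)$ has compact closure in $N$.}
\end{gathered}
\end{equation}

Call a subset of the time-$t_i$ slice \emph{$T$-regular} if it is unscathed on $[t_i,T]$, satisfies $|\Rm|\leq1/t$ there, and the lengths of its tangent vectors change by a factor of at most $11/10$ during that time.

\begin{lemma}\label{lem-prop}
Given $\kappa>0$ and $L\geq1$, the following holds for all small dyadic $T$ and all large $i$. Let $x$ lie outside $\S_{9/16}$, and be joined to $\S_*$ by a $T$-regular path of length at most $i/2$. Suppose that $B=B_{t_i}(x,\sqrt T)$ is $T$-regular, that $\Vol B_{t_i}(x,\sqrt T/4)\geq\kappa T^{3/2}$, and that
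\begin{equation}\label{eq-anchor}
\int_B(1-v_t)^2\leq T^{7/4}\qquad\text{for all dyadic }t\in[t_i,T].
\end{equation}
Then $B'=B_{t_i}(x,L\sqrt T)$ is $T$-regular. At time $t_i$ we have $\int_{B'}|\Rm|^2\leq C$, and balls of radius $r\leq\sqrt T$ centred in $B'$ have volume at least $cr^3$. Here $c$ and $C$ are independent of $i$ and $T$.
\end{lemma}

\begin{proof}
The assumption on $x$ ensures that the sets below lie in $Z'_{i,t}$. At time $T$, the set $B\cap\{v_T<\frac12\}$ has volume at most $CT^{7/4}$. So \eqref{eq-energy} gives $\int_BR\leq CT^{3/4}$, which is much smaller than $\sqrt T$. By Lemma \ref{lem-gap}, $B_T(x,100L\sqrt T)\times[T/8,T]$ is unscathed with $|\Rm|\leq\eta/T$, where $\eta$ is a small fixed number.

Put $\tau_j=2^{-j}T$ and $D_j=B_T(x,2L\sqrt T+10\sqrt{\tau_j})$. We claim that, as long as $\tau_j\geq2t_i$,
\begin{equation}\label{eq-induct}
D_j\times[\tau_{j+1},T]\text{ is unscathed, with }|\Rm|\leq\eta/T+Kt^{-3/4},
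\end{equation}
for a constant $K=K(\kappa,L)$. This holds for $j=0$, so assume it for $j$. Because $t^{-3/4}$ is integrable and $T$ is small, lengths in $D_j$ change by a factor of at most $11/10$ on $[\tau_{j+1},T]$.

In the metric $\gamma_i(T)$, the ball $D_j$ has a Sobolev--Poincar\'e constant and lower volume ratios controlled by $\kappa$ and $L$. The same is therefore true at time $\tau_j$. By \eqref{eq-anchor}, the average of $v_{\tau_j}$ over $B$ is at least $\frac34$. So \eqref{eq-energy} and the $L^6$ Sobolev inequality give
\[
\Vol\big(D_j\cap\{v_{\tau_j}<\tfrac12\}\big)\leq C\tau_j^3 .
\]
As $R\leq C/\tau_j$ on $D_j$, another use of \eqref{eq-energy} yields
\begin{equation}\label{eq-intR}
\int_{D_j}R(\cdot,\tau_j)\leq C\tau_j ,
\end{equation}
with $C$ independent of $K$.

Now apply Lemma \ref{lem-gap} at time $\tau_j$ at each point of $D_{j+1}$. It shows that $D_{j+1}$ is unscathed back to time $\tau_j/8$, and that $|\Rm|^2\leq C\tau_j^{-3/2}$ on $D_{j+1}\times[\tau_{j+2},\tau_{j+1}]$. This fixes $K$ and proves \eqref{eq-induct} for $j+1$.

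The regularity of $B'$ and the volume bound follow. For the $L^2$ bound, take $\tau_j=2t_i$, integrate \eqref{eq-gap} over $B'$, and use \eqref{eq-intR}.
\end{proof}

\begin{prop}\label{prop-path}
Let $\sigma:[0,\ell)\to N$ be a unit speed path of finite length, starting on $\S_*$ and staying outside $\S_{5/8}$. Suppose that for some $\eta>0$ the balls $B(\sigma(s),4\eta(\ell-s))$ have compact closure, and lie in charts in which $\gamma$ is equivalent to the Euclidean metric, uniformly in $s$. Then $\sigma$ converges to a point of $N$. For some $T>0$, a neighbourhood of this point is $T$-regular for all large $i$.
\end{prop}

\begin{proof}
Put $B_s=B(\sigma(s),\eta(\ell-s))$ and $D_s=\bigcup_{s'\leq s}B_{s'}$. Decreasing $\eta$, we may assume that these sets lie outside $\S_{9/16}$ and that $B_0\subset\{z<\frac78\}$. Take $T$ small and dyadic, and define $s_T$ by $\eta(\ell-s_T)=4\sqrt T$. The set $D_0$ is $T$-regular by Proposition \ref{prop-flow}(a).

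Suppose that $D_s$ is $T$-regular for some $s\leq s_T$. Join $B_0$ to $B_s$ by a chain of overlapping balls $B_{s'}$ whose radii $\varrho$ decrease geometrically. By \eqref{eq-energy} and the Poincar\'e inequality, the averages of $v_t$ over consecutive balls differ by at most $C\sqrt{t/\varrho}$. Summing, and using the Sobolev inequality on $B_s$, we find
\[
\|1-v_t\|_{L^6(B_s)}\leq C\sqrt t ,
\]
with $C$ independent of $s$, $T$ and $i$.

So the integral of $(1-v_t)^2$ over any ball of radius $\sqrt T$ in $B_s$ is at most $CT^2$. Lemma \ref{lem-prop} applies to all such balls, with $L=100/\eta$ and a fixed $\kappa$. In particular $D_{s+\sqrt T}$ is $T$-regular.

After finitely many steps we reach $s_T$. The lemma then applies to the ball of radius $L\sqrt T=25(\ell-s_T)$ about $\sigma(s_T)$, and bounds $r_i$ from below on the ball of half that radius. Now use \eqref{eq-max}.
\end{proof}

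\begin{cor}\label{cor-L2}
We have $\int_N|\Rm|^2<\infty$.
\end{cor}

\begin{proof}
Let $\mathcal K\subset N$ be compact and lie outside $\S_*$. Choose a smooth, compact, connected domain $\mathcal K'$ outside $\S_{5/8}$ whose interior contains $\mathcal K\cup\S_*$. Every point of $\mathcal K'$ is the limit of a path as in Proposition \ref{prop-path}, so $\mathcal K'$ is $T$-regular for some $T$.

Let $t=2t_i$. Arguing as for \eqref{eq-intR}, we get $\int_{\mathcal K'}R\leq Ct+C(\mathcal K')t^2$, with the first constant independent of $\mathcal K'$. For large $i$, Lemma \ref{lem-gap} applies at time $t$ at each point of $\mathcal K$, with a universal $\kappa$. Integrating \eqref{eq-gap} and letting $i\to\infty$ bounds $\int_{\mathcal K}|\Rm|^2$ independently of $\mathcal K$.
\end{proof}

The next argument adapts the first variation of \cite{AJ,Co} to a limit that is not yet known to be an extension.

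\begin{prop}\label{prop-static}
The limit $(N,\gamma)$ is smooth and static vacuum, with a potential satisfying $c\leq V\leq C$. Its boundary has mean curvature $H_+=H$.
\end{prop}

\begin{proof}
If $H_+\equiv H$, let $O=\emptyset$. Otherwise, let $O\subset\S$ be a small open disc with $H_+<H$ on $\overline O$. Put $\S'=\S\setminus O$.

Let $h$ be a symmetric tensor, compactly supported in the interior of $N$, which is a finite sum of tensors that are smooth in harmonic charts. Transfer it to tensors $h_i$ on $M_i$ using the charts, and put $\sigma=\sqrt{t_i}$. Then
\[
R(\hat\gamma_i+\sigma h_i)=R(\hat\gamma_i)+\sigma f_i ,
\]
where $f_i$ converges weakly in $L^2$ to the linearisation $DR_\gamma(h)$. Choose smooth $F_i\leq f_i-\sqrt\sigma|f_i|$, supported in a fixed compact subset of the interior and uniformly bounded on the collar, with $\|F_i-f_i\|_{L^2}\to0$.

For the metric $\hat\gamma_i+\sigma h_i$, define $\varphi_i$ and $a_i$ as in Section \ref{S-glue}, and let $P_i(y,\cdot)$, $y\in\S$, be the Poisson kernel. Along a subsequence these converge locally to limits $\varphi$, $a$ and $P$. The limits do not depend on $h$, because the perturbation changes harmonic functions by $O(\sigma)$ in the energy norm.

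Solve $-\Delta w_i=F_i$ with $w_i=0$ on $\S$ and at infinity. As for $\psi$ in Proposition \ref{prop-energy}, $w_i$ is uniformly bounded. For a constant $\lambda\geq0$, set
\[
\Lambda_i=\lambda+\max_{\S'}\Big(-\frac{\p_\nu w_i}{\p_\nu\varphi_i}\Big),\qquad u_i=1-\frac\sigma8(w_i+\Lambda_i\varphi_i).
\]
For large $i$, the metric $u_i^4(\hat\gamma_i+\sigma h_i)$ has $R\geq0$ and boundary mean curvature at most $H$. It is admissible by Lemma \ref{lem-outer}. Since $m_i-\m_B=o(\sigma)$, equation \eqref{eq-mass} gives
\[
\frac1{4\pi}\int\varphi_iF_i\leq\Lambda_i(a_i-m_i)+o(1).
\]

Taking $h=0$ and $\lambda=1$ shows that $a\geq\m_B$. Now take $\lambda=0$, and recall that $\p_\nu w_i(y)=\int P_i(y,\cdot)F_i$. We obtain
\[
\min_{y\in\S'}\int_NV_y\,DR_\gamma(h)\leq0,\qquad V_y:=\varphi+\frac{4\pi(a-\m_B)}{\p_\nu\varphi(y)}P(y,\cdot).
\]
As $h$ varies, these integrals form a linear subspace of $C(\S')$ containing no positive function. By the Hahn--Banach theorem, some probability measure on $\S'$ annihilates this subspace. Let $V$ be the corresponding average of the functions $V_y$.

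Then $V$ is harmonic, $V\geq\varphi$, and $V$ tends to $0$ at $O$. By the maximum principle in $M_i$, it is bounded outside $\S_{1/2}$. It also satisfies $\nabla^2V-(\Delta V)\gamma-V\Ric=0$ weakly. Hence $\nabla^2V=V\Ric$ and $R=0$. Elliptic regularity in harmonic coordinates shows that $\gamma$ and $V$ are smooth in the interior.

Along geodesics normal to $\S$ we have $V''=\Ric(\nu,\nu)V$, so $V$ is smooth up to $\S$. On $\S$,
\[
0=\Delta V=\Delta_\S V+H_+\p_\nu V+\Ric(\nu,\nu)V .
\]
At a zero of $V$ the right-hand side would be positive, by the Hopf lemma. So $V>0$ on $\S$, and $O=\emptyset$. The lower bound on $V$ now follows from Lemma \ref{lem-cap}.
\end{proof}

\section{Completeness of the limit}\label{S-complete}

Put $U=\log V$ and $\bar\gamma=V^2\gamma$. This metric is uniformly equivalent to $\gamma$, and the static equations read
\[
\Ric_{\bar\gamma}=2\,dU\otimes dU\geq0,\qquad\Delta_{\bar\gamma}U=0 .
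\]
In this section and in Lemmas \ref{lem-decay} and \ref{lem-sections}, geometric quantities refer to $\bar\gamma$ unless marked otherwise.

If $\overline{B(x,r)}$ is compact and misses $\S$, Anderson's estimate \cite{A00} gives $|\nabla U|^2+|\Ric_\gamma|\leq C/r^2$ at $x$. Elliptic regularity, after pulling back by the exponential map, then gives $r^k|\nabla^k\Rm|(x)\leq C_k\sup_{B(x,r)}|\Rm|$.

\begin{prop}\label{prop-complete}
The manifold $N$ is complete.
\end{prop}

\begin{proof}
Suppose not. Let $\rho(x)$ be the supremum of the radii of compact balls about $x$. From each $x$ with $\rho(x)<\operatorname{dist}(x,\S)$, there is a geodesic along which $\rho$ decreases to $0$ at unit speed. Choose $x_0$ outside $\S_*$ such that $d=\rho(x_0)$ is much smaller than $\operatorname{dist}(x_0,\S_*)$, and put $B_0=B(x_0,d/10)$. We will find such a geodesic from $\overline{B_0}$ to which Proposition \ref{prop-path} applies.

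\emph{A geodesic with small curvature.} Let $Q(x)$ be the supremum of $|\Ric_\gamma|$ on $B(x,\rho(x)/100)$. The Bochner formula for the Ricci-flat metric $\gamma+V^2d\tau^2$ gives $\Delta|\Ric_\gamma|^2\geq-C\rho^{-2}|\Ric_\gamma|^2$. Since $\Ric\geq0$, the mean value inequality bounds $Q(x)^2$ by a multiple of the average of $|\Ric_\gamma|^2$ over $B(x,\rho(x)/50)$. By volume doubling and Corollary \ref{cor-L2},
\[
\int_{B(x_0,3d)}Q^2<\infty .
\]

For small $\veps$, consider the points with $\rho=\veps$ on the above geodesics from $\overline{B_0}$. They form a compact set, in which we choose a finite $\veps/2$-net. The distance $\ell(x)$ from $x\in B_0$ to the net lies between $\rho(x)-\veps$ and $\rho(x)-\veps/2$. So it is realised by a geodesic in $N$, which is unique for almost every $x$.

Let $\Psi_\lambda(x)$ be the point of this geodesic at distance $\lambda\ell(x)$ from the net. The map $\Psi_\lambda$ is injective almost everywhere, and by Bishop's inequality it multiplies volumes by at least $\lambda^3$. For $\lambda\geq\veps/d$ we have $\lambda d/2\leq\rho\circ\Psi_\lambda\leq3\lambda d$. Therefore
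\[
\int_{B_0}\int_{\veps/d}^1\lambda^2Q(\Psi_\lambda(x))^2\,d\lambda\,dx\leq\int_{\veps/d}^1\frac{d\lambda}\lambda\int_{\Psi_\lambda(B_0)}Q^2\leq C ,
\]
with $C$ independent of $\veps$.

Choose $x$ for which the inner integral is at most its average, and let $\veps\to0$. We obtain a geodesic $\alpha:(0,\ell]\to N$ with $\rho(\alpha(r))=r$ and $\int_0^\ell r^2Q(\alpha(r))^2\,dr<\infty$. Hence $|\nabla_\gamma^2V|\leq Cr^{-3/2}$ on $B(\alpha(r),r/300)$. Integrating gives $|\nabla V|\leq Cr^{-1/2}$ there. So
\[
|\Rm|\leq C/r,\qquad|\nabla\Rm|\leq C/r^2\qquad\text{on }B(\alpha(r),r/600).
\]

\emph{No collapse along $\alpha$.} Let $\Theta$ be the Fermi coordinate map of $\alpha$, on the cone $\{(r,y):0<r<r_0,\ |y|<r/1000\}$. For small $r_0$ it is a local diffeomorphism. The pulled-back metric is Euclidean up to $O(r)$, and has bounded Christoffel symbols.

Let $\eta=10^{-4}$ and, for $r\ll r_0$, let $\mathcal B_r$ be the Euclidean ball of radius $\eta r$ about $(r,0)$. Call a unit vector at a point of $\mathcal B_r$ \emph{outgoing} if it makes an angle at most $\eta$ with $\p_r$. If $r_0$ is small, outgoing geodesics remain in the cone for time $r_0/2$. They end in a fixed compact set, on which $\Theta$ is at most $n_0$-to-one.

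Suppose that $q\in N$ has $n$ preimages in $\mathcal B_r$. The outgoing vectors at each preimage cover a definite fraction of the unit sphere in $T_qN$. So some unit vector at $q$ has at least $cn$ outgoing lifts. Following these for time $r_0/2$ gives $cn$ distinct lifts of a single vector, and these must have distinct base points. Thus $n\leq n_0/c$, and $\Vol\Theta(\mathcal B_r)\geq cr^3$.

With the curvature bound, this shows that the injectivity radius at $\alpha(r)$ is at least $cr$. So Proposition \ref{prop-path} applies to a path from $\S_*$ that finishes along $\alpha$. It shows that $\alpha(r)$ converges in $N$ as $r\to0$, contradicting $\rho(\alpha(r))=r$.
\end{proof}

\section{The ends of the limit}\label{S-ends}

Let $r$ be the distance from $\S$. Since $\Ric\geq0$, the manifold $N$ has finitely many ends, and $\{s\leq r\leq2s\}$ is covered by at most $C(\eta)$ balls of radius $\eta s$ \cite{Liu}. Closed surfaces in $N$ separate, because they do so in $M_i$.

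\begin{lemma}\label{lem-decay}
We have $\int^\infty\sup_{\{r=s\}}|\nabla U|\,ds<\infty$. Consequently $V$ has a limit on each end. Moreover $|\Rm|\leq k(r)$ for a nonincreasing function $k$ with $\int^\infty sk(s)\,ds<\infty$.
\end{lemma}

\begin{proof}
Let $F$ be a component of $\{r>2^j\}$. Its complement is connected and closed surfaces separate, so $\p F$ is connected. By the covering property and the Cheng--Yau Harnack inequality, there is a fixed $\theta<1$ such that $\osc_{\p F}U$ is at most $\theta$ times the oscillation of $U$ on the $2^{j-1}$-neighbourhood of $\p F$.

Fix an end. Let $E_j$ be the component of $\{r>2^j\}$ containing it, and let $U_j^+$ and $U_j^-$ be the maximum and minimum of $U$ on $\p E_j$. By the maximum principle both sequences are eventually monotone. They are bounded, so they have finite total variation. The Harnack inequality gives
\[
(1-\theta)(U_j^+-U_j^-)\leq\sum_{l=j\pm1}\big(|U_l^+-U_j^+|+|U_l^--U_j^-|\big).
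\]
Hence the oscillations of $U$ on the sets $E_j\setminus E_{j+1}$ are summable.

If $F$ is a bounded component of $\{r>2^j\}$ and $F'\subset F$ is a component of $\{r>2^{j+1}\}$, then likewise $\osc_{F'}U\leq\theta\osc_FU$. The gradient estimate now shows that the suprema of $r|\nabla U|$ over dyadic annuli are summable. As $|\Rm|\leq C|\nabla U|^2$, all the claims follow.
\end{proof}

\begin{lemma}\label{lem-sections}
Each end of $(N,\gamma)$ is either asymptotically flat or diffeomorphic to $T^2\times[0,\infty)$. In the second case there are scales $s_k\to\infty$ such that, after rescaling lengths by $1/s_k$, the following hold in the end.
\begin{enumerate}[(i)]
\item There are functions $f_k$ close to $r$, with all derivatives bounded and $|\nabla f_k|\geq\frac12$ on $\{\frac14\leq f_k\leq4\}$.
\item The cross-sections $\Gamma_k=\{f_k=1\}$ have bounded diameter, and their second fundamental forms are bounded and at least $-o(1)$.
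\item The area of $\Gamma_k$ tends to $0$, as does its Gauss curvature with all derivatives.
\item Each fixed homotopy class of loops in the end has representatives on $\Gamma_k$ of bounded length.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-decay}, the results of Kasue \cite[\S1]{Ka} apply, after filling in $\S$ arbitrarily. They state that $r$ has no critical points at large distances, so that each end is a product. They also state that
\[
b(x)=\lim_{s\to\infty}\big(s-\operatorname{dist}(x,\{r=s\})\big)
\]
satisfies $b/r\to1$, $|\nabla b|=1$ almost everywhere, and $\nabla^2b\geq-\int_b^\infty k$ in the support sense.

Rescale by $1/s$ for large $s$, and pull back by the exponential map at points with $\frac18\leq r\leq8$. As $s\to\infty$, the metrics converge smoothly to flat ones. The functions $b$ and $r$ subconverge to a common limit, which has unit gradient and Hessian between $0$ and $1/r$. Let $f$ be the Riemannian mollification of $b$ at a small fixed scale. Then $f$ satisfies (i), $\nabla f$ is close to $\nabla b$, and $\nabla^2f\geq-o(1)$. With the covering property, this gives (ii) for $\Gamma=\{f=1\}$.

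Thus $\Gamma$ has bounded area and Gauss curvature at least $-o(1)$, so it is a sphere or a torus. In the first case the end is asymptotically flat. This is Reiris' theorem \cite{Re}, which applies to any complete static vacuum end diffeomorphic to $S^2\times[0,\infty)$ with $V$ bounded away from zero.

Suppose that $\Gamma$ is a torus. By Gauss--Bonnet, the average of the absolute value of its curvature tends to $0$. The diameter and derivative bounds then make the curvature tend to $0$ smoothly. If the rescaled areas were bounded below, the end would have cubic volume growth. As $\Ric\geq0$, its blow-down would be a smooth flat cone, whose link cannot be a torus. So (iii) holds along some sequence $s_k$.

For (iv), take a loop on one distant cross-section, in the unscaled metric, and move it outwards along normal geodesics. Since $\int^\infty sk(s)\,ds<\infty$, the Hessian bound shows that $b$ increases along them at a rate at least $\frac12$. Jacobi fields along them then grow at most linearly. After time $s_k$ the loop has length at most $Cs_k$. Project it to $\Gamma_k$ along $\nabla f_k$.
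\end{proof}

By Lemma \ref{lem-decay}, these conclusions hold equally for $\gamma$, up to a constant rescaling.

\begin{prop}\label{prop-min}
The manifold $(N,\gamma)$ is a minimiser, and its boundary is strictly outer-minimising.
\end{prop}

\begin{proof}
\emph{The main end.} Cut each end along a cross-section, and embed the remaining compact part in $M_i$. Exactly one cross-section separates $\S$ from the infinity of $M_i$. Along a subsequence it always belongs to the same end, which we call the main end.

Let $\Gamma$ be any distant cross-section of the main end, and let $S_i$ be the outermost least-area surface enclosing it in $M_i$. Then $S_i$ is connected and outer-minimising, and $|S_i|\geq|\S_*|-\delta>|\S|$. The inequality of Huisken and Ilmanen \cite{HI} between the Hawking and ADM masses gives
\begin{equation}\label{eq-HI}
m_i\geq\sqrt{\frac{|S_i|}{16\pi}}\Big(1-\frac1{16\pi}\int_{S_i\cap\Gamma}H_\Gamma^2\Big).
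\end{equation}
The integral $\int_\Gamma H_\Gamma^2$ passes to the limit under weak $W^{2,2}$ convergence. On a toroidal end it can be made arbitrarily small, by Lemma \ref{lem-sections}, and then \eqref{eq-HI} contradicts Lemma \ref{lem-mu}. So the main end is asymptotically flat.

Now let $\Gamma$ be a large coordinate sphere. By the same contradiction, $S_i$ meets $\Gamma$. As $S_i$ is connected and has bounded area, the density estimate keeps it in a fixed compact part of the end. Since $\Gamma$ is outer-minimising in the end, $|S_i|\to|\Gamma|$. Thus the Hawking mass of $\Gamma$ is at most $\m_B$. Letting $\Gamma$ go to infinity, we see that the main end has mass at most $\m_B$.

\emph{Enclosing areas.} The function $b$ is subharmonic for $\bar\gamma$ and has unit gradient, so $\{s\leq b\leq2s\}$ has volume at least $cs$ in each end. By the density estimate, a locally area-minimising boundary has area at least $c$ in every distant dyadic annulus that it crosses.

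Consider a connected least-area surface separating $\S_*$ from the main end. Its area is bounded, so it cannot lie wholly far out in that end. It therefore meets, and hence stays within, a fixed compact subset of $N$. Transferring it to $M_i$ shows that its area is at least $|\S_*|-\delta/2$. This argument is unaffected if the other ends are capped off sufficiently far out, or, up to a small error, if the metric is perturbed slightly in $C^0$.

\emph{There are no other ends.} Suppose that there are. We cap them off so as to create scalar curvature.

Regard $M_i$ as a subset of $S^3$. A toroidal cross-section cuts off a compact piece on the side of its end. By Alexander's theorem, this piece or its complement is a solid torus. In either case it can be replaced by a solid torus so that the result is again $S^3$. Doing this for each toroidal end in turn selects a meridian class in each. Filling along these classes, and filling the other spherical ends with balls, turns $N$ into $\R^3$ minus a ball.

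Truncate a toroidal end at $\Gamma_k$, and work in the rescaled metric. By Lemma \ref{lem-sections}, $\Gamma_k$ is conformal to a flat torus by a factor tending smoothly to $1$. Fix a function $\psi(f_k)$ that vanishes for $f_k\leq\frac14$ and is strictly subharmonic for $\frac14<f_k\leq1$. For example, take $\exp(-\Lambda/(f_k-\frac14))$ with $\Lambda$ large.

Given a small $\eta>0$ and then $k$ large, we can add to $1-\eta\psi(f_k)$ a much smaller term, supported in $\{f_k\geq\frac12\}$, to get a function $u$ such that $u^4\gamma$ induces a flat metric on $\Gamma_k$. The metric $u^4\gamma$ has $R>0$ on $\{\frac14<f_k\leq1\}$, and the outward mean curvature of $\Gamma_k$ is at least $-C\eta$.

This flat torus bounds a flat solid torus with the chosen meridian, namely the quotient of a round solid cylinder by a screw motion. Its boundary has mean curvature $2\pi$ divided by the length of the meridian, which is at least $c>0$ by Lemma \ref{lem-sections}(iv). For small $\eta$, attaching it produces a corner with the favourable sign. Any other asymptotically flat end is treated in the same way, using a large coordinate sphere and the convex body given by Weyl's embedding theorem.

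Now attach $\Omega$, and smooth the corners by Miao's method \cite{Mi02}. By the first two steps, this gives $\veps$-competitors for every $\veps>0$, which converge smoothly away from the corners as $\veps\to0$. The functions $v$ of Proposition \ref{prop-energy}(b) tend to $1$ in $L^2_{\rm loc}$ on the truncated copy of $N$. So that proposition forces $R=0$ there outside $\S_{1/2}$. This is a contradiction.

Thus $N$ has one end, and is diffeomorphic to $\R^3$ minus a ball. By the second step and Lemma \ref{lem-outer}, its boundary is strictly outer-minimising. So $N$ is admissible, and its mass is at most $\m_B$.
\end{proof}

\section{Existence of minimisers and strict monotonicity}\label{S-main}

\begin{thm}\label{thm-exist}
Suppose that $\m_B(\Omega)<\infty$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Omega$ has a minimiser whose boundary is strictly outer-minimising and has $H_+>0$;
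\item some minimising sequence is compact at the boundary;
\item some enlargement satisfies $\m_B(\Omega\cup W)=\m_B(\Omega)$.
\end{enumerate}
Given a sequence as in \textup{(ii)}, or $W$ as in \textup{(iii)}, there is a smooth static vacuum minimiser with $H_+=H$ that contains the limiting collar, or $W$, minus its outer boundary.
\end{thm}

\begin{thm}\label{thm-mono}
Suppose that $\m_B(\Omega)<\infty$, and let $\Omega\cup W$ be an enlargement. Then
\[
\m_B(\Omega\cup W)\geq\m_B(\Omega).
\]
The inequality is strict unless $W$, minus its outer boundary, is isometric to a neighbourhood of the boundary in a static vacuum minimiser for $\Omega$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm-exist} and \ref{thm-mono}]
We use two standard facts. The first concerns a complete asymptotically flat manifold with $R\geq0$ and corners of the favourable sign. It can be approximated by smooth metrics with $R\geq0$ that are harmonically flat at infinity \cite{Mi02,Br}. The approximation is uniform, is smooth on compact sets away from the corners, and the masses converge.

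Second, if $\S$ is strictly outer-minimising with positive mean curvature, then nearby parallel surfaces are outer-minimising. Indeed, their least-area enclosures converge to $\S$ in volume. By the density estimate they lie in a thin mean convex collar, where the divergence theorem applies as in Lemma \ref{lem-outer}.

Assume (ii). All leaves of the collar are outer-minimising in the given extensions, for large $i$. Attaching $\Omega$, approximating, and rescaling the coordinate $z$ gives (H).

Assume instead that $\m_B(\Omega\cup W)\leq\m_B(\Omega)$. Parametrise $W$ by $\S\times[0,2]$ so that the leaves with $z\leq1$ are mean convex and outer-minimising in $W$. They remain outer-minimising when any admissible extension of $\Omega\cup W$ is attached. Attaching a minimising sequence and approximating again gives (H). Proposition \ref{prop-energy}(a) then shows that $\m_B(\Omega)\leq\m_B(\Omega\cup W)$, which proves the inequality in Theorem \ref{thm-mono}.

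In both cases, Propositions \ref{prop-static}, \ref{prop-complete} and \ref{prop-min} provide the required minimiser. So (ii) and (iii) each imply (i), and the rigidity in Theorem \ref{thm-mono} follows.

Finally, assume (i), and let $W$ be a thin collar of the boundary in the minimiser. The constant sequence proves (ii). The complement of $W$ is an admissible extension of $\Omega\cup W$ with mass $\m_B(\Omega)$, which proves (iii).
\end{proof}

\begin{remark}
Under the conditions of Theorem \ref{thm-exist}, the Bartnik mass is unchanged if extensions are required to satisfy $H_+=H$, or to have strictly outer-minimising boundary, since the minimiser does both. In particular the masses $\m_2$ and $\m_3$ of \cite{Mc} then agree, without the convexity condition imposed there.
\end{remark}

\end{document}
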